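# Sharp exponents in the Aleksandrov–Krylov estimates for Itô processes with drift in $L_d$

Claude

*Autonomous unpublished manuscript*

**Abstract.** For Itô processes with drift in $L_d$, Krylov estimated occupation integrals by the $L_d$ norm of $f(x)$ and by the $L_{d+1}$ norm of $f(t,x)$. For uniformly nondegenerate processes we lower these exponents, with constants that depend on the drift only through its norm. In the elliptic estimate we reach the sharp Pucci threshold. We determine the sharp parabolic threshold for Pucci's trace class, and for the usual ellipticity class if $d=2$ or the ellipticity ratio $K$ is at least $(2d-1)^2$. For such $K$ it is $d+1-2d/(\sqrt K+1)$. The parabolic result is new even without drift.

## 1. Results

Let $d\ge2$ and
$$x_t=x_0+\int_0^t\sigma_s\,dw_s+\int_0^tb_s\,ds,\qquad a_t=\tfrac12\sigma_t\sigma_t^*,$$
with progressively measurable coefficients. Let $\tau_R$ be the exit time from $B_R\ni x_0$. For $K\ge1$ consider two classes of symmetric matrices:
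$$\mathcal S_K=\{I\le a\le KI\},\qquad \mathcal T_K=\{a\ge I,\ \operatorname{tr}(a-I)\le K-1\}\subset\mathcal S_K .$$
Up to a linear time change, $\mathcal S_K$ is Krylov's class $\mathbb S_\delta$ with $K=\delta^{-2}$. The class $\mathcal T_K$ measures ellipticity by the trace, as Pucci did [Pu]. It is the convex hull of $I$ and the matrices $I+(K-1)\nu\otimes\nu$, $|\nu|=1$.

Throughout, $\mathcal A$ is one of these classes, and
$$a_t\in\mathcal A,\qquad |b_t|\le\mathfrak b(x_t),\qquad \|\mathfrak b\|:=\|\mathfrak b\|_{L_d(\mathbb R^d)}<\infty .$$
We ask for which $p\in[1,\infty)$ the following estimates hold for all such processes, all $R$ and all Borel $f\ge0$, with $N=N(d,K,p,\|\mathfrak b\|)$:
$$\mathbb E\int_0^{\tau_R}f(x_t)\,dt\le NR^{2-d/p}\|f\|_{L_p(B_R)},\tag{E$_p$}$$
$$\mathbb E\int_0^{\tau_R}f(t,x_t)\,dt\le NR^{2-(d+2)/p}\|f\|_{L_p((0,\infty)\times B_R)}.\tag{P$_p$}$$

### Previous results

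Krylov [K1, Theorems 1.1 and 4.1] proved (E$_d$) and (P$_{d+1}$), in a weighted form that also covers degenerate $a_t$. In [K2] he proved (E$_p$) for $p\ge d_0$, where $d_0<d$ is not explicit and depends on $\|\mathfrak b\|$; see also [JW]. Dong and Krylov [DK] obtained an exponent independent of the drift under a smallness condition in a Morrey norm. They point out that this does not give constants depending only on $\|\mathfrak b\|$.

Without drift, the sharp elliptic exponent was found by Astala, Iwaniec and Martin [AIM] for $d=2$. For $d\ge3$ it was found recently by Chen, Trudinger and Wang [CTW] for both classes, and independently by Hung and Wu [HW] for the trace class. These results say that, for measurable $a(x)\in\mathcal A$, a ball $B$, $u\in C^2(B)\cap C(\bar B)$ and $p>p_{\rm ell}(\mathcal A)$,
$$\sup_Bu\le\sup_{\partial B}u_++C(d,K,p,B)\|(a:D^2u)_-\|_{L_p(B)}.\tag{1.1}$$
For $p<p_{\rm ell}(\mathcal A)$ this fails, even for $u$ smooth on $\bar B$. Here
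$$p_{\rm ell}(\mathcal T_K)=\max\Big\{\frac d2,\ \frac{dK}{K+d-1}\Big\},$$
and $p_{\rm ell}(\mathcal S_K)$ is the explicit number $P_d(K)\in[d/2,d)$ of [CTW, Theorem 1.2]. The two agree if $d=2$. The extension to first-order terms noted in [CTW] requires a drift in $L_{2p}$, where $2p>d$.

In the parabolic case, exponents $d+1-\varepsilon$ with a non-explicit $\varepsilon>0$ were known; see [Ca], and [K3] for singular drifts. The discussion in [L+, §9] records this, together with the failure of each exponent below $d$ for large $K$. One space dimension is studied in [DL]. I know of no previous determination of the parabolic threshold for $d\ge2$.

### New results

**Theorem 1.** *For both classes and all $d\ge2$, $K\ge1$, estimate* (E$_p$) *holds for every $p>p_{\rm ell}(\mathcal A)$. It fails for $p<p_{\rm ell}(\mathcal A)$.*

Define
$$p_*=\begin{cases}\dfrac{dK}{K+d-1},&K\le(d-1)^2,\\[3mm] d+1-\dfrac{2d}{\sqrt K+1},&K\ge(d-1)^2,\end{cases}\qquad\quad p_{\rm par}=\max\Big\{\frac{d+2}2,\ p_*\Big\}.$$

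**Theorem 2.**

(i) *For $\mathcal T_K$ and all $d\ge2$, $K\ge1$, estimate* (P$_p$) *holds if and only if $p>p_{\rm par}$.*

(ii) *The same is true for $\mathcal S_K$ if $d=2$ or $K\ge(2d-1)^2$.*

The failures in both theorems occur already for $b=0$. Thus a drift in $L_d$, however large, does not affect the thresholds. In Krylov's notation, for $a_t\in\mathbb S_\delta$ with $\delta\le1/(2d-1)$, the parabolic estimate holds exactly when
$$p>1+d\,\frac{1-\delta}{1+\delta}.$$
In particular, no exponent below $d+1$ works for all $\delta$.

One parabolic case is not settled here. For $\mathcal S_K$ with $d\ge3$ and $K<(2d-1)^2$, Theorem 2 only places the threshold in $[p_{\rm par},d]$.

Sections 3 and 4 prove an integral inequality, for $p>d$ and $p<d$ respectively. Section 5 turns it into an estimate without drift, Section 6 adds the drift, and Section 7 proves sharpness.

## 2. Notation and tools

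We write $Z=(\alpha,A)\in\mathbb R\times\mathrm{Sym}_d$ and use the natural scalar product on this space. Put
$$\mathcal Du=(u_t,D^2u),\qquad \mathcal P(Z)=\min_{a\in\mathcal A}\,(1,a)\cdot Z .$$
"Periodic" means $\mathbb Z^{1+d}$-periodic, and $\langle\cdot\rangle$ is the mean over $(0,1)^{1+d}$. If $Z(t,x)$ is continuous and periodic and $\varepsilon>0$, a partition of unity gives a smooth periodic $a(t,x)\in\mathcal A$ with
$$(1,a)\cdot Z\le\mathcal P(Z)+\varepsilon .\tag{2.1}$$

For a bounded open $\Omega\subset\mathbb R^{1+d}$ set
$$W_p(Z)=\inf_{\varphi\in C_c^\infty(\Omega)}\frac1{|\Omega|}\int_\Omega\mathcal P(Z+\mathcal D\varphi)_+^p .\tag{2.2}$$
This does not depend on $\Omega$, by the usual covering argument. One set is filled, up to small measure, with disjoint parabolically rescaled copies of an inner approximation of the other, and $\varphi$ is rescaled to $r^2\varphi(t/r^2,x/r)$. Our main task is to decide when $W_p(m,I)>0$ for some $m\ge0$.

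**Probabilistic facts.** Let $\rho_r$ be the minimum of $r^2$ and the exit time from $B_r(x_0)$. By [K1, Theorem 1.1 and Corollary 1.2] and [K2, §2],
$$\mathbb E\tau_R\le NR^2,\qquad \mathbb E\rho_r\ge r^2/N,\qquad (\mathrm E_{d_0})\text{ holds},\tag{2.3}$$
where $N$ and $d_0\in(d/2,d)$ depend only on $d,K,\|\mathfrak b\|$. As in [K1], estimates valid for all our processes are also used conditionally, after a stopping time. The scaling $x_t\mapsto r^{-1}x_{r^2t}$ preserves $\mathcal A$ and $\|\mathfrak b\|$.

**Bellman equations.** Let $0\le f\in C_c^\infty$. In the parabolic case let $U_r=(-\infty,r^2)\times B_r$. In the elliptic case let $U_r=B_r$ and drop the time variable. The problem
$$\partial_tV+\max_{a\in\mathcal A}a:D^2V+f=0\ \text{ in }U_r,\qquad V=0\ \text{ on }\partial U_r$$
has a solution $V_r\in C(\bar U_r)$ that is classical in $U_r$ and satisfies $0\le V_r\le r^2\sup f$. Moreover,
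$$|DV_2|\le C(d,K)\sup f\quad\text{in }U_1.\tag{2.4}$$
These facts follow from the Evans–Krylov theorem and the interior $C^{1,\alpha}$ estimate; see [K4, CKS]. We say that (H$_p$) holds if, for all such $f$,
$$V_2(0)\le C(d,K,p)\|f\|_{L_p}.\tag{H$_p$}$$
By (1.1), the elliptic (H$_p$) holds for $p>p_{\rm ell}(\mathcal A)$.

## 3. The integral inequality for $p>d$

**Proposition 3.** *Let $d<p<d+1$ and $p>d+1-2d/(\sqrt K+1)$. For $\mathcal S_K$, and hence for $\mathcal T_K$, there is $m>0$ with $W_p(m,I)>0$.*

The idea of integrating Morse counts against a power of a parameter is used in [CTW]; compare also [Gu]. Here we count contact points in space-time. We keep only those that create, join or end a component, and we shift the Hessian in just one direction, over which we then average.

### 3.1. A counting identity

Fix a unit vector $e$ and $s\ge0$, $s\ne1$. Let $w\in C^\infty(\mathbb R^{1+d})$ coincide, outside a compact subset of $\Omega$, with
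$$w^\infty=(1-s)t+\tfrac12\big(|x|^2-s(e\cdot x)^2\big).$$
A point is *regular* if $w_t\det D^2w\ne0$ there. Its *index* is the number of negative eigenvalues of $\operatorname{diag}(w_t,D^2w)$. For $X_0=(t_0,x_0)$ put
$$Y(X_0)=\{(t,x):t\ge t_0,\ w(t,x)<w(X_0)+Dw(X_0)\cdot(x-x_0)\}.$$
Let $E(w)$ consist of the regular points $X_0$ of the following three types, where $\varepsilon>0$ is small.

- **(0)** The index is $0$.
- **(a)** The index is $1$ and $w_t>0$. For a vector $v$ with $v\cdot D^2w\,v<0$, the points $(t_0,x_0\pm\varepsilon v)$ lie in different components of $Y(X_0)$.
- **(b)** The index is $1$ and $w_t<0$. The component of $Y(X_0)$ containing $(t_0+\varepsilon,x_0)$ does not meet $\{t=t_0\}$.

Condition (a) does not depend on $v$, since the negative directions form two opposite convex cones. A path witnessing the failure of (a) or (b) persists, after translation, under small changes of $X_0$. Hence $E(w)$ is Borel.

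**Lemma 4.** $\displaystyle\int_{\Omega\cap E(w)}w_t\det D^2w=(1-s)_+^2\,|\Omega|$.

*Proof.* The Krylov–Tso map $\Theta=(Dw,\,w-x\cdot Dw)$ has Jacobian $\pm w_t\det D^2w$. It is proper, since outside $\Omega$ it equals the diffeomorphism $\Theta^\infty$ associated with $w^\infty$. For almost every $(\xi,h)$, the set $\Theta^{-1}(\xi,h)$ of *contact points* is therefore finite and consists of regular points.

For almost every $(\xi,h)$ these points also have distinct times. Indeed, each local inverse of $\Theta$ satisfies $w_t\,dt=x\cdot d\xi+dh$. Where two branches have equal times, they have different $x$ and so different differentials $dt$. Thus their times agree only on a hypersurface.

Fix such a pair $(\xi,h)$, and let $N_0,N_a,N_b$ count the contact points of the three types. We claim that
$$N_0-N_a-N_b=1_{s<1}.\tag{3.1}$$
Put $\psi=w-\xi\cdot x-h$, so that contact points are the solutions of $\psi=0$, $D\psi=0$. Let
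$$Y_t=\{\psi<0\}\cap([t,\infty)\times\mathbb R^d),$$
and let $k(t)$ be the number of components of $Y_t$. At a contact point, $Y(X_0)=Y_{t_0}$.

We apply Morse theory to the time function on the manifold with boundary $\{\psi\le0\}$; see, for example, [La]. On bounded time intervals, away from the contact points with $w_t>0$, there is a bounded vector field $\partial_t+V\cdot D$ pointing strictly inward along $\{\psi=0\}$. Noncompactness causes no difficulty, because $w_t$ is bounded and $|D\psi|\to\infty$ as $|x|\to\infty$. Near a contact point with $w_t>0$, the set $\{\psi<0\}$ has the form $\{t<g(x)\}$, where $Dg=0$ and $D^2g=-D^2w/w_t$ at that point.

As $t$ decreases, the homotopy type of $Y_t$ thus changes only at these points, by the attachment of a cell along the negative directions of $D^2w$. So $k$ increases by one at points of type (0), decreases by one at points of type (a), and is otherwise unchanged. For large $T$,
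$$k(-T)-k(T)=N_0-N_a .\tag{3.2}$$

If $s<1$, then $k(T)=0$, the set $Y_{-T}$ is bounded, and its slice at time $-T$ is an ellipsoid.

If $s>1$, then $k(T)=1$ and the slice at time $-T$ has two components. They are joined to $Y_T$ by the lines $x=\pm\lambda e$ with $\lambda$ large. In fact, every point of $Y_{-T}$ with large $|x|$ is joined to $Y_T$ by increasing $t$.

In both cases exactly one component of $Y_{-T}$ meets $\{t=-T\}$, and all the others are bounded. At an earliest point in the closure of one of the others we have $\psi=0$, $D\psi=0$, $w_t<0$ and $D^2w>0$. This point is of type (b), and it is unique because contact times are distinct. Conversely, every contact point of type (b) arises from exactly one such component. Hence $k(-T)=1+N_b$, and (3.2) gives (3.1).

Integrate (3.1) over a ball $\mathcal B$ containing $\Theta(\Omega)\cup\Theta^\infty(\Omega)$. With $O=\Theta^{-1}(\mathcal B)=(\Theta^\infty)^{-1}(\mathcal B)$, the area formula gives
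$$\int_{O}1_{E(w)}\,w_t\det D^2w=1_{s<1}|\mathcal B|=(1-s)_+^2|O|.$$
On $O\setminus\Omega$ the index is $0$ if $s<1$ and $2$ if $s>1$, so the integrand there equals $(1-s)_+^2$. The lemma follows. ∎

### 3.2. Integration in $s$

Write $p=d+\gamma$ and $\kappa=(1-\gamma)/(1+\gamma)$, so that $\gamma,\kappa\in(0,1)$. Let
$$u=t+|x|^2/2+\varphi,\qquad\varphi\in C_c^\infty(\Omega),\qquad(\alpha,A)=\mathcal Du.$$
Assume for now that $\alpha\det A\ne0$ almost everywhere. Put
$$w^s=u-s\big(t+\tfrac12(e\cdot x)^2\big),\qquad \eta=e\cdot A^{-1}e,$$
$$J_s=w^s_t\det D^2w^s=(\alpha-s)(1-s\eta)\det A.$$

The key observation is that
$$E(w^s)\subset E(u)\quad\text{up to a null set}.\tag{3.3}$$
To see this, let $X_0\in E(w^s)$ be regular for $u$. Its index for $u$ is at most its index for $w^s$. If it is $0$, we are done. Otherwise a negative direction for $u$, temporal or spatial, is also negative for $w^s$. Since
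$$s\big(t-t_0+\tfrac12(e\cdot(x-x_0))^2\big)\ge0\quad\text{for }t\ge t_0,$$
the set $Y(X_0)$ for $u$ is contained in the corresponding set for $w^s$. So condition (a) or (b) passes from $w^s$ to $u$.

For a nonsingular $(\alpha,A)$ of index at most one, let $r$ be the supremum of those $s$ for which $\operatorname{diag}(\alpha-s,A-se\otimes e)$ has index at most one. Explicitly,
$$r=\max\{\alpha,1/\eta\}\ \text{ if }A>0,\qquad r=\frac{\alpha}{\max\{1,\alpha\eta\}}\ \text{ otherwise}.$$
Let $E=\Omega\cap E(u)$. This set does not depend on $e$. By (3.3), $E\cap\{s<r\}$ contains $\Omega\cap E(w^s)$ up to a null set. At its remaining points $J_s\le0$, because they are singular or of index one for $w^s$. Lemma 4, applied to $u$ and to $w^s$, gives
$$\int_E\big(J_0-J_s1_{s<r}\big)\ge\big(1-(1-s)_+^2\big)|\Omega|.\tag{3.4}$$

For bounded $(\alpha,A)$ the integrand is at most $C\min\{s,1\}$. For $s<r$ this holds because $r$ is bounded and $J_s$ is a polynomial in $s$ with bounded coefficients. For $s\ge r$ the integrand is positive only at index zero, where $J_0\le C\alpha\le Cr$. We may therefore integrate (3.4) against $\gamma(1-\gamma)s^{\gamma-2}ds$ by Tonelli's theorem. Direct integration gives
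$$\begin{aligned}F_e&:=\gamma(1-\gamma)\int_0^\infty(J_0-J_s1_{s<r})s^{\gamma-2}ds\\&=\det A\,\big[\gamma\alpha r^{\gamma-1}+(1-\gamma)(1+\alpha\eta)r^\gamma-\gamma\kappa\eta r^{\gamma+1}\big],\end{aligned}$$
that is,
$$F_e=\begin{cases}\alpha^\gamma(1+\kappa\alpha\eta)\det A,&r=\alpha,\\ r^{\gamma-1}(\alpha+\kappa r)\det A,&r=1/\eta.\end{cases}\tag{3.5}$$
Let $F=\operatorname{Av}_eF_e$ be the average over the unit sphere. It is homogeneous of degree $p$, and we have shown that
$$F(Z)\le C|Z|^p,\qquad \int_EF(\mathcal Du)\ge(1+\kappa)|\Omega|.\tag{3.6}$$

### 3.3. The sign of $F$

Put $\mu=d/\kappa>d$ and $K_p=(\mu+d-1)^2$. Then $p=d+1-2d/(\sqrt{K_p}+1)$, so $K<K_p$. Write $A=A_+-A_-$ for the decomposition into positive and negative parts.

**Lemma 5.** *Let $(\alpha,A)$ be nonsingular of index at most one. If $\mu\alpha+\operatorname{tr}A_+-K_p\operatorname{tr}A_-\le0$, then $F(\alpha,A)\le0$.*

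*Proof.* Suppose first that $A>0$, and let $\bar\lambda=\operatorname{tr}A/d$. Then $\alpha\le-\kappa\bar\lambda$ and $r=1/\eta\le e\cdot Ae$. Since $\gamma<1$,
$$\frac{F_e}{\kappa\det A}\le r^{\gamma-1}(r-\bar\lambda)\le\bar\lambda^{\gamma-1}(r-\bar\lambda)\le\bar\lambda^{\gamma-1}(e\cdot Ae-\bar\lambda).$$
The right side has average zero.

Otherwise $A$ has exactly one negative eigenvalue, and by homogeneity we may take $\alpha=1$. Write $A^{-1}=\operatorname{diag}(-\zeta_0,y_2,\dots,y_d)$ with $\zeta_0,y_j>0$. The hypothesis says that
$$\zeta_0\le\zeta(y):=\frac{K_p}{\mu+\sum_j1/y_j}.$$
By (3.5), $F_e=\phi(\eta)\det A$, where
$$\phi(\eta)=1+\kappa\eta\ \ (\eta\le1),\qquad\phi(\eta)=\eta^{1-\gamma}+\kappa\eta^{-\gamma}\ \ (\eta\ge1).$$
For $\eta\ge1$ we have $\phi'(\eta)=\kappa\eta^{-1-\gamma}((1+\gamma)\eta-\gamma)$. Thus $\phi\in C^1$ and
$$\kappa/\max\{1,\eta\}\le\phi'(\eta)\le\kappa .\tag{3.7}$$
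Since $\det A<0$ and $\phi$ is increasing, it suffices to prove that
$$\Lambda(y):=\operatorname{Av}_e\,\phi\Big(\sum_{j\ge2}y_je_j^2-\zeta(y)e_1^2\Big)\ge0 .$$

Suppose that $y_j=M:=\max_iy_i\ge1$. The argument of $\phi$ is then at most $M$. Because $\mu\ge d-1$,
$$0\le\partial_j\zeta\le\Big(\frac{\mu+d-1}{\mu M+d-1}\Big)^2\le\Big(\frac2{M+1}\Big)^2\le\frac1M .$$
By (3.7), $\partial_j\Lambda\ge(\kappa/d)(1/M-\partial_j\zeta)\ge0$. Hence lowering the largest coordinates together, until all coordinates are at most $1$, does not increase $\Lambda$.

Once all $y_j\le1$, only the linear part of $\phi$ occurs, and
$$\mu\Lambda(y)=\mu+\sum_jy_j-\zeta(y).$$
This is nonnegative, since $(\mu+\sum y_j)(\mu+\sum1/y_j)\ge(\mu+d-1)^2$ by Cauchy–Schwarz. ∎

*Proof of Proposition 3.* Choose $\lambda>1$ with $\lambda K<K_p$, and put $m=\mu/\lambda$. On the closed cone $\{\mu\alpha+\operatorname{tr}A_+-K_p\operatorname{tr}A_-\ge0\}$, the function
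$$\lambda\mathcal P(m\alpha,A)=\mu\alpha+\lambda\operatorname{tr}A_+-\lambda K\operatorname{tr}A_-$$
is positive except at the origin. It is therefore at least $c|(\alpha,A)|$ there. By Lemma 5 and (3.6), $F\le C\,\mathcal P(m\alpha,A)_+^p$ wherever $F$ is defined, and so
$$\int_\Omega\mathcal P(mu_t,D^2u)_+^p\ge c|\Omega|.$$

To remove the assumption $\alpha\det A\ne0$ a.e., replace $\varphi$ by $\vartheta\varphi$. By Fubini's theorem the assumption holds for almost every $\vartheta$, and we let $\vartheta\to1$. Finally, passing to $u(mt,x)$ gives $W_p(m,I)\ge c$. ∎

## 4. The integral inequality for $p<d$

**Proposition 6.** *Let $\mathcal A=\mathcal T_K$ and $\max\{2,p_*\}<p<d$. Then $W_p(m,I)>0$ for some $m\ge0$.*

We adapt the shifted inequality for adjoint solutions of Hung and Wu [HW]. The new point is a polynomial, replacing the determinant, that fits both kinds of extreme points of $\mathcal T_K$.

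### 4.1. The polynomial

Put $d'=d/(d-1)$, $\theta=1-1/p_*$ and $\beta=d'\theta\in[0,1)$. For parameters $c>0$ and $0\le\varrho<1/d$ define
$$P(\alpha,A)=\frac{(1-(d-1)\varrho)\det A+c\,\alpha\,\sigma_{d-1}(A)}{1+\varrho},\qquad m=\frac\varrho c,\qquad Z_0=(m,I),$$
where $\sigma_k$ is the $k$th elementary symmetric function of the eigenvalues. Then $P(Z_0)=1$.

The polynomial $P$ is a positive multiple of $\sigma_d(\operatorname{diag}(c'\alpha,A))$ for some $c'>0$. Let $\Gamma\ni Z_0$ be the corresponding Gårding cone. It is open and convex, $P$ vanishes on $\partial\Gamma$, and $\bar\Gamma$ contains $\{\alpha\ge0,\ A\ge0\}$. The concavity of $P^{1/d}$ on $\Gamma$ gives Gårding's inequality
$$DP(Z')\cdot Z\ge d\,P(Z')^{1/d'}P(Z)^{1/d}\qquad(Z,Z'\in\Gamma).\tag{4.1}$$

Now $P$ is affine in the directions $(1,0)$ and $(0,\nu\otimes\nu)$, and hence so is $DP$. Move backward from $Z_0$ in one of these directions until $P=1-\beta$, and call the resulting point $\hat Z\in\Gamma$. Let $\mathcal C$ be the convex hull of all the vectors $DP(\hat Z)$. By Euler's identity,
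$$T\cdot Z_0=d(1-\beta)+\beta=d(1-\theta)\qquad(T\in\mathcal C).\tag{4.2}$$

We have $(1+\varrho)DP(Z_0)=(cd,I)$. Differentiation shows that $(1+\varrho)DP(\hat Z)$ equals, for the two kinds of directions respectively,
$$\big(cd,\ \ell I\big)\quad\text{and}\quad\Big(cd\,\ell,\ \ \nu\otimes\nu+\big(1-\beta(1-\varrho^2)\big)(I-\nu\otimes\nu)\Big),\tag{4.3}$$
where $\ell=1-\theta(1+\varrho)$. We choose the parameters as follows.

- If $K\ge(d-1)^2$, put $\delta=K^{-1/2}$, $\varrho=(1-(d-1)\delta)/d$ and $c=\delta/d$. Then $p_*=d(1+\varrho)/(1+\delta)$, so $\ell=\delta$ and $\beta(1-\varrho^2)=1-\delta^2$. The vectors (4.3) are positive multiples of $(1,I)$ and $(1,I+(K-1)\nu\otimes\nu)$.
- If $K<(d-1)^2$, put $\varrho=0$ and $c=p_*/(dK)$. Then $\ell=1/p_*$ and $\beta=1-1/K$. The vectors (4.3) are positive multiples of $(1,Kp_*^{-2}I)$ and $(1,I+(K-1)\nu\otimes\nu)$. Here $K\le p_*^2$, because $(\sqrt K-1)(\sqrt K-d+1)\le0$. So $(1,I)$ lies between the first vector and the average of the second over $\nu$.

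In both cases, for every $a\in\mathcal T_K$ a positive multiple of $(1,a)$ lies in $\mathcal C$. By (4.2), this multiple is
$$T(a)=\frac{d(1-\theta)}{m+\operatorname{tr}a}\,(1,a).$$

The next lemma is a parabolic analogue of a theorem of Faraco and Zhong [FZ].

**Lemma 7.** *For smooth periodic $\varphi$ we have $\langle(P1_\Gamma)(Z_0+\mathcal D\varphi)\rangle\ge1$.*

*Proof.* For periodic $v$ with bounded $\mathcal Dv$,
$$\langle P(Z_0+\mathcal Dv)\rangle=1.\tag{4.4}$$
For the determinant term this invariance is classical. For the other term, the tensor $\sigma^{ij}=\partial\sigma_{d-1}/\partial A_{ij}$ is divergence free. The Euler–Lagrange expression of $\alpha\sigma_{d-1}(A)$ is therefore $-\sigma^{ij}v_{ijt}+\sigma^{ij}v_{tij}=0$. This proves (4.4) for smooth $v$, and mollification gives the general case.

Let $\mathcal V$ be the family of continuous periodic $v\le\varphi$ such that $T\cdot(Z_0+\mathcal Dv)\ge0$ in distributions for all $T$ in the dual cone of $\Gamma$. These are degenerate parabolic inequalities with constant coefficients, so $\mathcal V$ is closed under maxima. It contains the constant $\min\varphi$.

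If $v\in\mathcal V$ and $h\in\mathbb R^{1+d}$, then $\mathcal V$ also contains
$$v(\cdot+h)-C|h|\quad\text{and}\quad\tfrac12\big(v(\cdot+h)+v(\cdot-h)\big)-C|h|^2,$$
where $C$ depends only on $\varphi$. Hence $v:=\sup\mathcal V$ is Lipschitz and semiconcave, and $v\in\mathcal V$ by Dini's theorem. The inequality for $T=DP(Z_0)$ bounds $\Delta v$ from below. So $\mathcal Dv$ is bounded, and $Z_0+\mathcal Dv\in\bar\Gamma$ a.e.

Almost everywhere on $\{v=\varphi\}$ we have $\mathcal Dv=\mathcal D\varphi$. Almost everywhere on $\{v<\varphi\}$ we have $Z_0+\mathcal Dv\in\partial\Gamma$. Indeed, suppose that $Z_0+\mathcal Dv\in\Gamma$ at a point $X_0\in\{v<\varphi\}$ where $v$ has a second-order Taylor polynomial $\Pi$. For $0<\varepsilon'\ll\varepsilon\ll1$, replacing $v$ near $X_0$ by $\max\{v,\Pi-\varepsilon|X-X_0|^2+\varepsilon'\}$ would give a larger member of $\mathcal V$.

The lemma now follows from (4.4). ∎

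### 4.2. Proof of Proposition 6

Let $a(t,x)\in\mathcal T_K$ be smooth and periodic, and put $T=T(a)$. A smooth uniformly parabolic operator on the space-time torus, without zeroth-order term, is Fredholm of index zero. Its kernel consists of the constants, and it has a smooth invariant probability density. So there is a smooth $G\ge0$ with $\langle G\rangle=1$ and $\langle GT\cdot\mathcal D\psi\rangle=0$ for all smooth periodic $\psi$.

For $s>0$ put
$$S=GT+s\,DP(Z_0),\qquad g=(G+s)^{d'}\Big(1-\frac{\beta G}{G+s}\Big).$$
We claim that
$$S\cdot Z\ge d\,g^{1/d'}P(Z)^{1/d}\qquad(Z\in\Gamma).\tag{4.5}$$
If $T=DP(\hat Z)$, then $S=(G+s)DP(Z')$, where $Z'=(G\hat Z+sZ_0)/(G+s)$ and $P(Z')=1-\beta G/(G+s)$. In this case (4.5) is (4.1). It extends to all $T\in\mathcal C$ by taking convex combinations.

The range of the operator $S\cdot\mathcal D$ consists of the functions of mean zero. By (4.2), we can therefore find a smooth periodic $\psi$ with
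$$S\cdot(\lambda Z_0+\mathcal D\psi)=d\,g,\qquad\lambda=\frac{\langle g\rangle}{s+1-\theta}.$$
By (4.5), $(P1_\Gamma)(\lambda Z_0+\mathcal D\psi)\le g$. Lemma 7 gives $\lambda^d\le\langle g\rangle$, that is,
$$\langle g\rangle\le(s+1-\theta)^{d'}.\tag{4.6}$$

Let $R(y,s)=(y+s)^{d'}-s^{d'}-d'ys^{d'-1}\ge0$. Since $g=(1-\beta+\theta s\partial_s)(G+s)^{d'}$ and $\langle G\rangle=1$, inequality (4.6) is equivalent to
$$(1-\beta+\theta s\partial_s)\langle R(G,s)\rangle\le R(1-\theta,s).\tag{4.7}$$
The conjugate exponent $p'$ lies in $(d',2)$. Hence
$$\int_0^\infty R(y,s)s^{p'-d'-1}ds=c_py^{p'},\qquad 0<c_p<\infty,$$
and $s^{p'-d'}R(y,s)$ vanishes at $0$ and at $\infty$. Multiply (4.7) by $s^{p'-d'-1}$ and integrate by parts. This gives
$$(1-\theta p')\langle G^{p'}\rangle\le1.$$
Since $p>p_*$, we have $\theta p'<1$. So $\|G\|_{L_{p'}}\le C$, independently of $a$.

Now take $\varphi\in C_c^\infty((0,1)^{1+d})$, extend it periodically, and put $Z=Z_0+\mathcal D\varphi$. Choose $a$ by (2.1). Then
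$$d(1-\theta)=\langle GT\cdot Z\rangle\le C\big(\langle\mathcal P(Z)_+^p\rangle^{1/p}+\varepsilon\big).$$
Letting $\varepsilon\to0$ gives $W_p(Z_0)>0$. ∎

## 5. The parabolic estimate without drift

**Proposition 8.** *If $p>(d+2)/2$ and $W_p(m,I)>0$ for some $m\ge0$, then the parabolic* (H$_p$) *holds.*

*Proof.* We first show that for $h>0$,
$$|\{V_1>2h\}\cap\{t>-1\}|\le Ch^{-p}\|f\|_{L_p}^p.\tag{5.1}$$
Let $q=mt+|x|^2/2$, $\varepsilon=h/(2m+1)$ and $g=V_1-h+\varepsilon q$. We have $g\le-h/2$ on $\partial U_1$, and $g\to-\infty$ as $t\to-\infty$. Thus $\Omega=\{g>0\}$ is relatively compact in $U_1$. It contains the set in (5.1).

Take a smooth convex $\chi$ with $\chi=0$ on $(-\infty,\eta/2]$ and $\chi'=1$ on $[\eta,\infty)$. Put $u=\varepsilon q-\chi(g)$. Testing $\mathcal P$ with the matrix that attains the maximum in the equation for $V_1$, we get
$$\mathcal P(\mathcal Du)\le(1-\chi'(g))\,\varepsilon(m+dK)+\chi'(g)f\le C\varepsilon1_{g<\eta}+f .$$
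By mollification, the function $-\chi(g)/\varepsilon$ may be used in (2.2). Letting $\eta\to0$ gives $\varepsilon^pW_p(m,I)|\Omega|\le\|f\|_{L_p}^p$, which proves (5.1).

We now telescope, as in [HW]. In $U_{1/2}$ the function $H=V_1-V_{1/2}$ is nonnegative and solves $H_t+a:D^2H=0$ for some measurable $a\in\mathcal A$. By the Krylov–Safonov Harnack inequality,
$$V_1\ge H\ge cH(0)\quad\text{on }(-1/4,-1/8)\times B_{1/4}.$$
So (5.1) gives $H(0)\le C\|f\|_{L_p}$. After scaling, this reads
$$V_r(0)-V_{r/2}(0)\le Cr^{2-(d+2)/p}\|f\|_{L_p}.$$
Sum over $r=2,1,\frac12,\dots$ and use $V_r(0)\to0$. ∎

## 6. Adding the drift

We treat both cases together. Let $z_t=x_t$ and $n=d$ in the elliptic case, and $z_t=(t,x_t)$ and $n=d+2$ in the parabolic case.

**Proposition 9.** *If* (H$_{p_0}$) *holds for some $p_0>1$, then* (E$_p$), *respectively* (P$_p$), *holds for every $p>p_0$.*

The point is that the drift is small at all but boundedly many dyadic scales. This is in the spirit of the idea of Safonov used in [K1].

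*Proof.* **Step 1: few scales are bad.** For $j\ge0$ and $r=2^{-j}$ put
$$\omega_j=\sup_x\,r^{1-d/d_0}\|\mathfrak b\|_{L_{d_0}(B_r(x))}.$$
Splitting $\mathfrak b$ at the heights $\eta/r$ and $1/(\eta r)$, where $0<\eta<1$, gives
$$\omega_j\le C\eta+C\|\mathfrak b1_{\eta<r\mathfrak b\le1/\eta}\|_{L_d}+\big(\eta^{d-d_0}\|\mathfrak b\|^d\big)^{1/d_0}.$$
The $d$th powers of the norms in the middle sum over $j$ to at most $(1+2\log_2(1/\eta))\|\mathfrak b\|^d$. Given $\vartheta\in(0,1)$, call $j$ *good* if $\omega_j\le\vartheta$. Taking $\eta$ small, we see that the number of bad $j$ is at most some $L=L(\vartheta,d,K,\|\mathfrak b\|)$.

**Step 2: an estimate at good scales.** A *cell* of generation $j$ is a half-open dyadic cube of side $r=2^{-j}$. In the parabolic case we multiply it by a dyadic time interval of length $r^2$. Let $Q^*$ be the union of a cell $Q$ and the cells of the same generation that touch it.

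Suppose that $Q$ has good generation, and that $E\subset Q$ is a finite union of cells with $|E|\le\vartheta|Q|$. Rescale to $r=1$ and apply Itô's formula to $V_2$, centred at the starting point, with smooth $0\le f\le1$ approximating $1_{\bar E}$ from above. By (H$_{p_0}$), (2.4) and (E$_{d_0}$), after scaling back,
$$\mathbb E\int_0^{\rho_r}1_E(z_t)\,dt\le Cr^2\vartheta^{1/p_0}+Cr\,\mathbb E\int_0^{\rho_r}|b_t|\,dt\le Cr^2\vartheta^{1/p_0}.\tag{6.1}$$
Here and below, $C$ may depend on $\|\mathfrak b\|$ but not on $\vartheta$.

Introduce the probability measure $G(E)=\mathbb E\int_0^\infty e^{-t}1_E(z_t)\,dt$. We use excursions, as in [K2]. Let $\gamma_1$ be the entrance time of $z_t$ into $\bar Q$. Let $\gamma_i'$ be the minimum of $\gamma_i+r^2$ and the next exit time from $B_r(x_{\gamma_i})$. Let $\gamma_{i+1}$ be the first time at or after $\gamma_i'$ at which $z_t\in\bar Q$.

The intervals $[\gamma_i,\gamma_i')$ cover all visits to $Q$, and $z_t\in Q^*$ on them. The conditional forms of (6.1) and (2.3) give
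$$G(E)\le C\vartheta^{1/p_0}r^2\sum_i\mathbb Ee^{-\gamma_i}\le C\vartheta^{1/p_0}G(Q^*).\tag{6.2}$$

**Step 3: iteration.** Fix $p_1\in(p_0,p)$. Let $X_j$ be the supremum of $G(E)/|E|^{1/p_1}$ over nonempty finite unions $E$ of cells of generation $j$. Replacing cells by their parents, we see that
$$X_0\le1,\qquad X_{j+1}\le2^nX_j.\tag{6.3}$$

Let $G_j$ equal $G(Q)/|Q|$ on each cell $Q$ of generation $j$. Its weak $L_{p_1'}$ quasinorm is at most $X_j$. The Hardy–Littlewood maximal operator $M$, parabolic where appropriate, is bounded on weak $L_{p_1'}$. So for disjoint cells $Q_k$ of generations at most $j$,
$$\sum_kG(Q_k^*)\le C\int_{\bigcup Q_k}MG_j\le CX_j\Big|\bigcup Q_k\Big|^{1/p_1}.\tag{6.4}$$

Suppose that the generations $i,\dots,j-1$ are all good, and let $E$ be a finite union of cells of generation $j$. The cells of generation $i$ in which $E$ has density greater than $\vartheta$ have total volume at most $|E|/\vartheta$. Their total $G$-measure is thus at most $\vartheta^{-1}X_i|E|^{1/p_1}$.

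Inside the other cells of generation $i$, take the maximal subcells in which $E$ has density greater than $\vartheta$. Let $Q_k$ be the maximal cells among their parents. The $Q_k$ are disjoint, cover the rest of $E$, and have generations in $[i,j-1]$. The density of $E$ in each of them lies in $(2^{-n}\vartheta,\vartheta]$, so $|\bigcup Q_k|\le2^n|E|/\vartheta$. By (6.2) and (6.4),
$$X_j\le\vartheta^{-1}X_i+C\vartheta^{1/p_0-1/p_1}X_j .$$

Fix $\vartheta$ so that the last coefficient is at most $1/2$. Then $X_j\le2\vartheta^{-1}X_i$ across any block of good generations, whatever its length. Using (6.3) at the bad generations, we obtain
$$\sup_jX_j\le(2^{n+1}/\vartheta)^{L+1}.$$
Thus $G(E)\le N|E|^{1/p_1}$ for open sets $E$, and hence for Borel sets. So $G$ has a density in $L_1$ and in weak $L_{p_1'}$, and therefore in $L_{p'}$. This means that
$$\mathbb E\int_0^\infty e^{-t}f(z_t)\,dt\le N\|f\|_{L_p}.$$
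Apply this conditionally at integer times and use (2.3):
$$\mathbb E\int_0^{\tau_1}f(z_t)\,dt\le N\|f\|_{L_p}\sum_{k\ge0}\mathbb P(\tau_1>k)\le N\|f\|_{L_p}.$$
Scaling gives the estimate for every $R$. ∎

**Proof of the estimates in Theorems 1 and 2.** The estimate in Theorem 1 follows from (1.1) and Proposition 9.

For Theorem 2, let $p>p_{\rm par}$ and choose $p_0\in(p_{\rm par},p)$ close to $p_{\rm par}$. If $d=2$ or $K\ge(2d-1)^2$, then $d\le p_{\rm par}<d+1$, and Proposition 3 applies to $p_0$ for both classes. Otherwise $2<p_{\rm par}<d$, and Proposition 6 applies to $p_0$ for $\mathcal T_K$. Propositions 8 and 9 now give (P$_p$). ∎

## 7. Sharpness

By Itô's formula and mollification of the coefficients, (E$_p$) with $b=0$ implies (1.1) for smooth $u$. So the failure asserted in Theorem 1 follows from the examples in [Pu, CTW].

For Theorem 2 it suffices to consider the smaller class $\mathcal T_K$ and $b=0$. Assume (P$_p$). The heat kernel belongs to $L_{p'}$ near its pole only if $p>(d+2)/2$, so this inequality is necessary. It remains to show that $p>p_*$. Put
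$$m=(\sqrt K+1-d)_+,\qquad Z_0=(m,I).$$

**Step 1: $W_p(Z_0)>0$.** Take $\varphi\in C_c^\infty((0,1)^{1+d})$, extend it periodically, and put $\varphi_k=k^{-2}\varphi(k^2t,kx)$. Choose $a$ by (2.1) for $Z_0+\mathcal D\varphi_k$. Run the diffusion with generator $a:D^2$ from the origin up to time $\rho_1$.

We have $(1,a)\cdot Z_0\ge d$. Itô's formula for $\varphi_k$, together with (P$_p$), gives
$$d\,\mathbb E\rho_1\le2k^{-2}\sup|\varphi|+\varepsilon+2^{d/p}N\langle\mathcal P(Z_0+\mathcal D\varphi)_+^p\rangle^{1/p}.$$
By (2.3), the left side is bounded below by a positive constant. Let $k\to\infty$ and $\varepsilon\to0$, and take the infimum over $\varphi$.

**Step 2: $W_p$ is convex in each of $\alpha,A_{11},\dots,A_{dd}$ separately.** Let $Z=\lambda Z_1+(1-\lambda)Z_2$, where $Z_1$ and $Z_2$ differ in just one of these entries. Take
$$\varphi=k^{-1}\psi(kt)\,\zeta\qquad\text{or}\qquad\varphi=k^{-2}\psi(kx_i)\,\zeta,$$
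with $\psi$ smooth and periodic, $\zeta$ a cutoff in the unit cube, and $k$ large. We can arrange that $Z+\mathcal D\varphi$ stays uniformly bounded and equals $Z_1$ and $Z_2$ on open sets with measures arbitrarily close to $\lambda$ and $1-\lambda$. Adding almost optimal test functions on these two sets gives $W_p(Z)\le\lambda W_p(Z_1)+(1-\lambda)W_p(Z_2)$.

**Step 3: a staircase.** This is an infinitesimal form of the staircase laminates used in [AFS]. The function
$$w(y_0,\dots,y_d)=W_p\big(my_0,\operatorname{diag}(y_1,\dots,y_d)\big)$$
is separately convex, hence continuous. It is homogeneous of degree $p$ and positive at $\mathbf 1=(1,\dots,1)$. Put
$$\theta_0=\frac m{m+d},\qquad\theta_i=\frac K{K+d-1+m}\quad(1\le i\le d),$$
and omit the coordinate $y_0$ if $m=0$. Then $\sum_i\theta_i=p_*$, and $\mathcal P$ vanishes at the points corresponding to $\mathbf 1-e_i/\theta_i$.

With $\ell_i=1/\theta_i-\eta$ we therefore have $w(\mathbf 1-\ell_ie_i)\le C\eta^p$. Since $p>1$, for small $\eta>0$ this gives
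$$\frac{w(\mathbf 1)-w(\mathbf 1-\ell_ie_i)}{\ell_i}>\theta_i\,w(\mathbf 1).$$
By continuity and convexity, there are $\theta_i'>\theta_i$ such that
$$w(y+\varepsilon e_i)\ge(1+\varepsilon\theta_i')\,w(y)$$
for $y$ near $\mathbf 1$ and $\varepsilon>0$. Increasing the coordinates one at a time and using homogeneity, we get
$$(1+\varepsilon)^p\ge\prod_i(1+\varepsilon\theta_i').$$
Letting $\varepsilon\to0$ yields $p\ge\sum_i\theta_i'>p_*$. This completes the proof of Theorem 2. ∎
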